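\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\Scal}{{\rm Scal}}

\newenvironment{proof}{\noindent{\it Proof}\rm.}{\hfill $\Box$\medskip}
\newenvironment{proofof}[1]{\bigskip\noindent{\it Proof of~#1.}\rm}{\hfill $\Box$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Reilly's inequality for the whole spectrum, in terms of the total mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the $k$-th Laplace eigenvalue of a closed $n$-dimensional
submanifold of Euclidean space is at most an absolute constant times the $k$-th
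eigenvalue of the round $n$-sphere having the same average of $|H|$, where $H$ is
the mean curvature vector. The constant is independent of $k$, of $n$ and of the
codimension, and the $L^1$ average cannot be replaced by an $L^p$ average with
$p<1$. In particular we answer Kokarev's question whether Reilly's inequality
extends to higher eigenvalues with the Weyl factor $k^{2/n}$ and a constant
depending only on $n$. For $n\ge3$ we obtain a comparison of the same kind, with
$L^2$ averages, for conformal immersions and for submanifolds of hyperbolic space.
\end{abstract}

\section{Introduction}\label{intro}

In \cite{Rei} Reilly bounded the first positive eigenvalue of the
Laplace--Beltrami operator on a closed manifold $M$ of dimension $n$, immersed in
$\R^N$, by an integral of its curvature. We write
$0=\lambda_0(M)<\lambda_1(M)\le\dots$ for the eigenvalues, $H$ for the trace of
the second fundamental form, so that $|H|=n$ on the unit sphere $\Sph^n$, and
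$\langle f\rangle$ for the average of a function $f$ over $M$. Reilly's inequality
is then $\lambda_1(M)\le\langle|H|^2\rangle/n$. In a simply connected space of
constant curvature $\kappa$ it takes the form
\begin{equation}\label{ReillyOne}
\lambda_1(M)\le\Big\langle\frac{|H|^2}{n^2}+\kappa\Big\rangle\,\lambda_1(\Sph^n),
\end{equation}
the hyperbolic case being due to El Soufi and Ilias \cite{ElIl}.

Extensions to higher eigenvalues have been of two kinds. Those based on
commutators \cite{Har,EHI} do not involve the codimension, and they lead to
$\lambda_k\le C(n)\|H\|_\infty^2k^{2/n}$, with the power of $k$ found in Weyl's
law \cite{ChCh,HaSt3}. They require the maximum of the curvature, because $|H|^2$
enters them integrated against the squares of unknown eigenfunctions. On the other
hand Kokarev \cite{Kok}, responding to a question of El Soufi, used test functions
with disjoint supports to prove
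$\lambda_k\le C(n,N)\langle|H|^2/n^2+\kappa\rangle\,k$. This bound retains the
average, but it depends on $N$ and has the wrong growth when $n\ge3$. Kokarev asked
\cite[Section 1.3]{Kok} whether submanifolds of $\R^N$ in fact satisfy
\begin{equation}\label{Question}
\lambda_k(M)\le C(n)\,\langle|H|^2\rangle\,k^{2/n}.
\end{equation}
(For recent extrinsic bounds on the harmonic mean of the first $n$ eigenvalues we
refer to \cite{ChGa}.)

We shall show that the answer is affirmative, and that considerably more is true:
\begin{equation}\label{MainIntro}
\lambda_k(M)\le C\,\Big\langle\frac{|H|}{n}\Big\rangle^2\lambda_k(\Sph^n)
\end{equation}
for all $k$, $n$ and $N$, with an absolute constant $C$. This improves on
\eqref{Question} in two respects. It uses only the $L^1$ norm of $H$, which stays
bounded when, for example, a convex hypersurface develops edges. It also gives the
correct order of magnitude jointly in $k$ and $n$, since the sphere is itself one
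of the competitors. We are not aware of an earlier bound with the second property,
even in terms of $\|H\|_\infty$. The best value of $C$ is not determined here.

The method is to study the larger operator $-\Delta+\theta|H|$ in place of
$-\Delta$. Its lowest eigenvalue is at most $\theta\langle|H|\rangle$, and its
quadratic form controls the curvature term in the commutator with the coordinate
functions. The control is only in a norm of negative order, but this is enough for
the trace identities of Harrell and Stubbe \cite{HaSt1,HaSt2}. Two inequalities
obtained in this way are presented in Section \ref{TraceSection} (see Theorem
\ref{TraceThm}). In Section \ref{MonoSection} we let $\theta$ grow with the
spectral parameter, which turns the first of them into a monotonicity formula and
proves \eqref{Question} with the $L^1$ norm (see Corollary \ref{WeylCor}). In high
dimensions the resulting bound is too large by a logarithm near the bottom of the
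spectrum. The second inequality removes this loss in Section \ref{LowSection},
where \eqref{MainIntro} is proved (see Theorem \ref{Main}). Section
\ref{ConfSection} deals with conformal immersions, and extends \eqref{ReillyOne} to
all $k$ and all $\kappa$, up to an absolute constant, when $n\ge3$. The last section
contains examples, one of which shows that the $L^1$ norm is the weakest possible.

\section{Trace inequalities for a Schr\"odinger operator with a curvature potential}
\label{TraceSection}

Throughout, $M$ is a smooth, closed, connected manifold of dimension $n\ge2$, and
$x:M\to\R^N$ is a smooth immersion. Unless otherwise stated $M$ carries the induced
metric. Gradients are regarded as vectors in $\R^N$, so that the $a$-th component
of $\nabla u$ is $\nabla x_a\cdot\nabla u$. We recall that
$\sum_a|\nabla x_a|^2=n$ and $\Delta x=H$.

For the sake of Section \ref{ConfSection} we allow a weight and a Dirichlet
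condition. Let $\rho$ be a smooth positive function on $M$, and set
\begin{equation}\label{nudef}
d\mu:=\rho\,d{\rm vol},\qquad
\Delta_\rho:=\rho^{-1}{\rm div}(\rho\nabla\,\cdot\,),\qquad
\nu:=\Delta_\rho x=H+\nabla\log\rho .
\end{equation}
Let $\Omega\subseteq M$ be open and nonempty. For $\theta\ge0$ we denote by
$L_\theta=-\Delta_\rho+\theta|\nu|$ the self-adjoint operator in
$L^2(\Omega,\mu)$ with quadratic form
\[
q_\theta(u)=\int\big(|\nabla u|^2+\theta|\nu|u^2\big)\,d\mu,\qquad
u\in H^1_0(\Omega).
\]
Its spectrum consists of eigenvalues $0\le E_0\le E_1\le\dots$, and $\{\phi_j\}$
will be any corresponding orthonormal basis of real eigenfunctions. We put
\[
T_j:=\int|\nabla\phi_j|^2d\mu,\qquad V_j:=\theta\int|\nu|\phi_j^2\,d\mu,\qquad
\mathcal N_\theta(z):=\#\{j:E_j\le z\},
\]
so that $E_j=T_j+V_j$. The eigenvalues of $L_0$ are written $\lambda_j$. By the
min-max principle,
\begin{equation}\label{minmax}
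\lambda_j\le E_j(\theta)\qquad\text{for all }\theta\ge0 .
\end{equation}
When $\Omega=M$ and $\rho=1$, of course, $\lambda_j=\lambda_j(M)$ and $\nu=H$.

\begin{theorem}\label{TraceThm}
Let $\theta>0$ and $z>0$. Then
\begin{equation}\label{First}
n\sum_j(z-E_j)_+^2\le\Big(1+\frac{z}{\theta^2}\Big)\sum_j(z-E_j)_+\,(4T_j+V_j),
\end{equation}
and for every $Z>z$,
\begin{equation}\label{Second}
\Big(n-\frac{z}{Z-z}\Big(4+\frac{Z}{\theta^2}\Big)\Big)\sum_j(z-E_j)_+
\le 2Z\,\mathcal N_\theta(Z).
\end{equation}
\end{theorem}

\noindent
Inequality \eqref{First} is of the type introduced by Yang \cite{Yan}. It differs
from the versions for submanifolds in \cite{Har,EHI,ChCh} in that the square of the
mean curvature does not occur.

Before giving the proof we record some properties of the vectors in $\R^N$ defined
by
\[
X_{jk}:=\int x\,\phi_j\phi_k\,d\mu,\qquad
D_{jk}:=\int\phi_k\nabla\phi_j\,d\mu,\qquad
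B_{jk}:=\int\nu\,\phi_j\phi_k\,d\mu,
\]
and of $v_{jk}:=(E_k-E_j)X_{jk}$, the matrix elements of the commutator
$[L_\theta,x]$. Note that $|v_{jk}|=|v_{kj}|$, and that $v_{jk}=0$ if $E_j=E_k$.
Part c) below is the trace identity of \cite{HaSt1,HaSt2}, whose short proof we
include.

\begin{proposition}\label{Elements}
For $\theta>0$ the following hold.

a)\quad $v_{jk}=D_{kj}-D_{jk}=-2D_{jk}-B_{jk}$.

b)\quad $\sum_k|D_{jk}|^2=T_j$.

c)\quad If $f$ is a real function that vanishes for large arguments, then
\begin{equation}\label{TraceID}
n\sum_jf(E_j)=\sum_{j,k:\,E_j<E_k}\frac{f(E_j)-f(E_k)}{E_k-E_j}\,|v_{jk}|^2 .
\end{equation}

d)\quad For $z>0$ let $\omega_k(z):=z/\max(z,E_k)$. Then
\begin{equation}\label{Bessel}
\sum_k\omega_k(z)\,|v_{jk}|^2\le\Big(2\sqrt{T_j}+\frac{\sqrt{zV_j}}{\theta}\Big)^2 .
\end{equation}
\end{proposition}

\begin{proof}
Multiplication by $x_a$ preserves $H^1_0(\Omega)$. We test the equation for
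$\phi_k$ with $x_a\phi_j$, test the equation for $\phi_j$ with $x_a\phi_k$, and
subtract. The result is $v_{jk}=D_{kj}-D_{jk}$. An integration by parts gives
\[
\int\nabla x_a\cdot\nabla(\phi_j\phi_k)\,d\mu=-\int\nu_a\phi_j\phi_k\,d\mu,
\]
that is, $D_{jk}+D_{kj}=-B_{jk}$, and a) follows. Part b) is Parseval's identity
for the components of $\nabla\phi_j$.

Testing the equation for $\phi_j$ with $x_a^2\phi_j$ shows that
\[
q_\theta(x_a\phi_j)-E_j\|x_a\phi_j\|^2=\int|\nabla x_a|^2\phi_j^2\,d\mu .
\]
After summation on $a$ this becomes $\sum_k(E_k-E_j)|X_{jk}|^2=n$, with absolute
convergence. We multiply by $f(E_j)$, which is nonzero for only finitely many $j$,
sum on $j$, and combine the terms $(j,k)$ and $(k,j)$. This yields c).

For d), fix $j$ and an integer $J$, abbreviate $\omega_k=\omega_k(z)$, and consider
\[
S:=\sum_{k\le J}\omega_k|B_{jk}|^2,\qquad w:=\sum_{k\le J}\omega_kB_{jk}\,\phi_k .
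\]
The function $w$ takes values in $\R^N$, and since $E_k\omega_k\le z$,
\[
\theta\int|\nu||w|^2d\mu\le\sum_aq_\theta(w_a)=\sum_{k\le J}E_k\omega_k^2|B_{jk}|^2\le zS .
\]
By the Cauchy--Schwarz inequality,
\[
S^2=\Big(\int\phi_j\,\nu\cdot w\,d\mu\Big)^2
\le\int|\nu|\phi_j^2\,d\mu\int|\nu||w|^2d\mu\le\frac{V_j}{\theta}\,\frac{zS}{\theta}.
\]
Letting $J\to\infty$ we get $\sum_k\omega_k|B_{jk}|^2\le zV_j/\theta^2$. As
$\omega_k\le1$, \eqref{Bessel} now follows from a), b) and the triangle inequality
in the space $\ell^2$ with weights $\omega_k$.
\end{proof}

\begin{proofof}{Theorem \ref{TraceThm}}
Write $t_j=(z-E_j)_+$. We claim that for $E_j<E_k$,
\[
\frac{t_j^2-t_k^2}{E_k-E_j}\le t_j\,\omega_k(z)+t_k\,\omega_j(z).
\]
There is equality if $E_k\le z$ or $E_j\ge z$. If $E_j<z<E_k$, the claim reduces to
$(z-E_j)E_k\le z(E_k-E_j)$, which holds because $E_j\ge0$. Hence \eqref{TraceID}
with $f(E)=(z-E)_+^2$, followed by \eqref{Bessel}, gives
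\[
n\sum_jt_j^2\le\sum_jt_j\sum_k\omega_k(z)|v_{jk}|^2
\le\sum_jt_j\Big(2\sqrt{T_j}+\frac{\sqrt{zV_j}}{\theta}\Big)^2 .
\]
The last square is at most $(1+z/\theta^2)(4T_j+V_j)$, which proves \eqref{First}.

For \eqref{Second} we take $f(E)=(z-E)_+$ in \eqref{TraceID} and divide the pairs
$E_j<E_k$ into two classes. For those with $E_k\le Z$ we use that the difference
quotient is at most $1$, and that $|v_{jk}|^2\le2|D_{jk}|^2+2|D_{kj}|^2$ by the
first formula in a). In view of b), their total contribution is at most
\[
2\sum_{E_j\le Z}T_j\le2Z\,\mathcal N_\theta(Z).
\]
A pair with $E_k>Z$ contributes only if $E_j<z$, and then
$E_k-E_j\ge E_k(Z-z)/Z$. The difference quotient is therefore at most
$t_j\,\omega_k(Z)/(Z-z)$. By \eqref{Bessel} with $Z$ in place of $z$, these pairs
contribute at most
\[
\sum_j\frac{t_j}{Z-z}\Big(4+\frac{Z}{\theta^2}\Big)(T_j+V_j)
\le\frac{z}{Z-z}\Big(4+\frac{Z}{\theta^2}\Big)\sum_jt_j .
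\]
Adding the two contributions gives \eqref{Second}.
\end{proofof}

\section{Monotonicity of Riesz means and bounds of Weyl type in terms of the total
mean curvature}\label{MonoSection}

Inequalities of Yang's type can be read as differential inequalities for Riesz
means, either in the spectral parameter \cite{HaHe} or in a coupling constant
\cite{Stu}; for manifolds of bounded mean curvature see \cite{HaSt3}. Here we vary
the two together. The factor $1+z/\theta^2$ in \eqref{First} must tend to $1$ if the
Weyl exponent is to be reached, and the choice $\theta\propto z^{3/4}$ achieves this
while producing exactly the combination $4T_j+V_j$.

Fix $\beta>0$, and for $r>0$ define
\begin{equation}\label{Fdef}
\theta(r):=\frac{r^{3/2}}{\beta^{1/2}},\qquad
F_\beta(r):=\sum_j\Big(1-\frac{E_j(\theta(r))}{r^2}\Big)_+^2 .
\end{equation}
Since $|\nu|$ is bounded and $L_0$ has compact resolvent, the eigenvalues and an
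orthonormal basis of eigenfunctions can be labelled so as to be analytic in
$\theta$ \cite[Chapter VII, Theorem 3.9]{Kat}. The sums in \eqref{First} and
\eqref{Fdef} do not depend on the labelling. The Feynman--Hellmann formula reads
$\theta\,dE_j/d\theta=V_j$. In particular the branches are uniformly Lipschitz, so
the sum in \eqref{Fdef} is locally finite and $F_\beta$ is of class $C^1$. Moreover
\[
\frac{d}{dr}\,\frac{E_j(\theta(r))}{r^2}=\frac{\frac32V_j-2E_j}{r^3}=-\frac{4T_j+V_j}{2r^3},
\]
whence
\[
F_\beta'(r)=r^{-5}\sum_j(r^2-E_j)_+\,(4T_j+V_j).
\]
For $z=r^2$ we have $z/\theta(r)^2=\beta/r$, and \eqref{First} becomes
\[
nF_\beta(r)\le(r+\beta)F_\beta'(r).
\]
Integration leads to the following statement.

\begin{theorem}\label{Mono}
For every $\beta>0$ the function
\[
r\mapsto\frac{F_\beta(r)}{(r+\beta)^n}
\]
is nondecreasing on $(0,\infty)$.
\end{theorem}

To make use of it we need information only on the ground state. We shall call a
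number $h>0$ {\it admissible} if
\begin{equation}\label{Adm}
E_0(\theta)\le\theta h\qquad\text{for all }\theta\ge h/n .
\end{equation}
If $\Omega=M$ and $\rho=1$, the constant trial function shows that
$h=\langle|H|\rangle$ is admissible.

\begin{corollary}\label{WeylCor}
Let $h$ be admissible, let $k\ge1$, and put $K:=(4k)^{1/n}$. Then
\begin{equation}\label{KBound}
\lambda_k\le16\,h^2K(K-1).
\end{equation}
In particular, every closed $n$-dimensional manifold immersed in $\R^N$ satisfies
\begin{equation}\label{WeylBound}
\lambda_k(M)\le16\,\langle|H|\rangle^2\,(4k)^{2/n}.
\end{equation}
\end{corollary}

\begin{remarks}\rm\

a) Since $\langle|H|\rangle^2\le\langle|H|^2\rangle$, \eqref{WeylBound} implies
\eqref{Question}.

b) If only \eqref{Question} is wanted, the device of adding a potential can be
combined directly with known results. By \cite[Theorem 2.1]{EHI} the eigenvalues
$e_0\le e_1\le\dots$ of $-\Delta+|H|^2/4$ satisfy
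$n\sum_{j<k}(e_k-e_j)^2\le4\sum_{j<k}(e_k-e_j)e_j$ for all $k$, and by
\cite[Corollary 2.1]{ChYa} this implies $e_k\le(1+4/n)k^{2/n}e_0$. As
$\lambda_k(M)\le e_k$ and $e_0\le\langle|H|^2\rangle/4$, \eqref{Question} holds with
$C(n)=1/4+1/n$. This shortcut gives neither the $L^1$ norm nor the dependence on $n$
in \eqref{MainIntro}, and it is not used below.
\end{remarks}

\begin{proofof}{Corollary \ref{WeylCor}}
Let $s:=(1-1/K)^{1/2}$, and choose
\[
r_0:=2hs,\qquad\beta:=2h/s,\qquad\text{so that}\qquad\theta(r_0)=2hs^2 .
\]
By the concavity of $t\mapsto1-4^{-t}$ we have $s^2\ge1-4^{-1/n}\ge3/(4n)$. Thus
\eqref{Adm} applies at $\theta(r_0)$ and gives $E_0\le2h^2s^2=r_0^2/2$, whence
$F_\beta(r_0)\ge1/4$. If $r+\beta>K(r_0+\beta)$, Theorem \ref{Mono} shows that
$F_\beta(r)>K^n/4=k$. No term in \eqref{Fdef} exceeds $1$, so at least $k+1$ terms
are nonzero, and $\lambda_k<r^2$ by \eqref{minmax}. Consequently
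\[
\sqrt{\lambda_k}\le Kr_0+(K-1)\beta=4h\sqrt{K(K-1)},
\]
which is \eqref{KBound}.
\end{proofof}

\section{On the lower part of the spectrum and the comparison with the round sphere}
\label{LowSection}

The distinct eigenvalues of $\Sph^n$ are $\ell(\ell+n-1)$, $\ell\ge0$, and the
spherical harmonics of degree at most $\ell$ span a space of dimension
\begin{equation}\label{dl}
d_\ell=\binom{n+\ell}{n}+\binom{n+\ell-1}{n}
\le\min\Big\{2\binom{n+\ell}{n},\ \binom{n+1+\ell}{\ell}\Big\}.
\end{equation}
Thus $\lambda_k(\Sph^n)=\ell(\ell+n-1)$ for $d_{\ell-1}\le k<d_\ell$. When $\ell$ is
small compared with $n$, the right side of \eqref{KBound} with $h=n$ exceeds this
value by a factor that can be as large as a multiple of $\log(n/\ell)$. The missing
information is that at low energies the counting function is multiplied by a large
factor over each interval of length comparable with $h^2/n$. It is supplied by
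\eqref{Second}.

\begin{proposition}\label{LowProp}
Let $h$ be admissible and let $m$ be an integer with $1\le m\le n/160$. Then
\begin{equation}\label{LowBound}
\lambda_k\le\frac{40\,m\,h^2}{n}\qquad\text{for all }k<\Big(\frac{n}{16m}\Big)^m .
\end{equation}
\end{proposition}

\begin{proof}
Set
\[
\delta:=\frac{10h^2}{n},\qquad\theta:=\frac{20mh}{n},\qquad
z_i:=\theta h+2i\delta\quad(0\le i\le m).
\]
Then $h/n\le\theta\le h/8$, $\theta h=2m\delta$ and $z_m=2\theta h$. For $i<m$ we
apply \eqref{Second} with $z=z_i+\delta$ and $Z=z_{i+1}$. Both numbers are at most
$2\theta h$, so
\[
\frac{z}{Z-z}\Big(4+\frac{Z}{\theta^2}\Big)\le\frac{8\theta h+4h^2}{\delta}
\le\frac{5h^2}{\delta}=\frac n2 .
\]
Since $\sum_j(z-E_j)_+\ge\delta\,\mathcal N_\theta(z_i)$, we obtain
\[
\mathcal N_\theta(z_{i+1})\ge\frac{n\delta}{8\theta h}\,\mathcal N_\theta(z_i)
=\frac{n}{16m}\,\mathcal N_\theta(z_i).
\]
By \eqref{Adm}, $\mathcal N_\theta(z_0)\ge1$. Therefore
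$\mathcal N_\theta(z_m)\ge(n/16m)^m$, and \eqref{LowBound} follows from
\eqref{minmax}, because $z_m=40mh^2/n$.
\end{proof}

Together, \eqref{KBound} and \eqref{LowBound} cover the whole spectrum.

\begin{theorem}\label{Main}
If $h$ is admissible, then $\lambda_k\le10^4\,(h/n)^2\lambda_k(\Sph^n)$ for all
$k\ge1$. In particular, for every closed manifold $M$ of dimension $n\ge2$ immersed
in a Euclidean space of any dimension, and for every $k\ge1$,
\begin{equation}\label{MainIneq}
\lambda_k(M)\le10^4\,\Big(\frac{1}{n\,\Vol(M)}\int_M|H|\,d{\rm vol}\Big)^2\lambda_k(\Sph^n).
\end{equation}
\end{theorem}

\begin{remarks}\rm\

a) The constant $10^4$ is chosen to keep the arithmetic short. For given $k$ and
$n$ it is better to use \eqref{KBound} or \eqref{LowBound}.

b) By Weyl's law, the limit $k\to\infty$ of \eqref{MainIneq} is
\[
\Vol(\Sph^n)^{1/n}\le100\,\Big\langle\frac{|H|}{n}\Big\rangle\,\Vol(M)^{1/n},
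\]
a form of the isoperimetric inequality of Allard \cite{All} and Michael and Simon
\cite{MiSi}. For sharp inequalities between the volume and the $L^2$ norm of $H$
see \cite{CaMe}.
\end{remarks}

\begin{proofof}{Theorem \ref{Main}}
Let $\ell\ge1$ be such that $d_{\ell-1}\le k<d_\ell$, and put $a:=\ell/n$. Since
$\lambda_k(\Sph^n)/n^2\ge\max(a,a^2)$, it is enough to show that
$\lambda_k\le10^4h^2\max(a,a^2)$.

Suppose first that $a\le1/576$. By \eqref{dl}, and because $576^2=3\cdot48^3$,
\[
k<\Big(\frac{e(n+2\ell)}{\ell}\Big)^\ell\le\Big(\frac{3n}{\ell}\Big)^\ell
\le\Big(\frac{n}{48\ell}\Big)^{3\ell}.
\]
Proposition \ref{LowProp} applies with $m=3\ell\le n/192$ and gives
$\lambda_k\le120\,a\,h^2$.

In the remaining cases we use \eqref{KBound}. The binomial theorem gives
$\binom{n+\ell}{n}\le(1+a)^n(1+1/a)^\ell$, and so by \eqref{dl},
\begin{equation}\label{Kest}
K=(4k)^{1/n}\le8^{1/n}(1+a)\Big(1+\frac1a\Big)^a .
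\end{equation}
The last factor increases with $a$, equals $2$ at $a=1$, and tends to $e$. If
$a\ge1$, then $K\le2\sqrt8\,e\,a$, and
\[
\lambda_k\le16h^2K^2\le512\,e^2a^2h^2<4000\,a^2h^2 .
\]
If $1/576\le a\le1$, then $K\le4\sqrt8<12$. As $1/n\le a$, \eqref{Kest} also shows
that
\[
\log K\le(\log8+1+\log577)\,a<9.5\,a .
\]
The function $K(K-1)/\log K$ increases for $K>1$ and is less than $54$ at $K=12$.
Hence $\lambda_k\le16\cdot54\cdot9.5\,a\,h^2<10^4a\,h^2$.
\end{proofof}

\section{Remarks on conformal immersions and submanifolds of hyperbolic space}
\label{ConfSection}

A submanifold of a sphere is also a submanifold of Euclidean space, and Theorem
\ref{Main} applies to it directly. The hyperbolic case is different, as the
integrand $|H|^2/n^2-1$ in \eqref{ReillyOne} need not be positive and its average
can be much smaller than either term. As in \cite{ElIl,Kok}, the natural setting is
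conformal.

Let $g_0$ be the metric induced by $x:M\to\R^N$, let $A^\circ$ be the trace-free part
of the second fundamental form, and let $g=y^{-2}g_0$, where $y$ is any smooth
positive function on $M$. We set $|A^\circ|_g^2:=y^2|A^\circ|^2$ and
\begin{equation}\label{Qdef}
Q:=\frac{1}{n(n-1)\Vol(M,g)}\int_M\big(\Scal_g+|A^\circ|_g^2\big)\,d{\rm vol}_g ,
\end{equation}
where $\Scal_g$ is the scalar curvature of $g$.

\begin{theorem}\label{Conf}
Let $n\ge3$. Then $Q>0$, and for all $k\ge1$,
\[
\lambda_k(M,g)\le4\cdot10^6\;Q\;\lambda_k(\Sph^n).
\]
\end{theorem}

\begin{proof}
Gradients, norms, $\Delta$ and $H$ refer to $g_0$. We take $\rho=y^{-n}$ in
\eqref{nudef}, so that $d\mu=d{\rm vol}_g$. Since $H$ is normal and $\nabla\log y$ is
tangent,
\begin{equation}\label{nuconf}
|\nu|^2=|H|^2+n^2|\nabla\log y|^2 .
\end{equation}
The Gauss equation and the conformal transformation law of the scalar curvature
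read
\begin{gather*}
\Scal_{g_0}+|A^\circ|^2=\frac{n-1}{n}|H|^2,\\
\Scal_g=y^2\big(\Scal_{g_0}+2(n-1)\Delta\log y-(n-1)(n-2)|\nabla\log y|^2\big).
\end{gather*}
An integration by parts gives
$\int y^2\Delta\log y\,d\mu=(n-2)\int y^2|\nabla\log y|^2d\mu$, and therefore
\[
n^2Q\,\mu(M)=\int y^2\big(|H|^2+n(n-2)|\nabla\log y|^2\big)\,d\mu>0 .
\]
For $n\ge3$ we have $n^2\le3n(n-2)$, so by \eqref{nuconf},
\begin{equation}\label{nuQ}
\int y^2|\nu|^2d\mu\le3n^2Q\,\mu(M).
\end{equation}

We next select a region on which $y$ varies by a bounded factor. For $s\in\R$ let
$\Omega_s:=\{s<\log y<s+1\}$, and let $\chi_s\in H^1_0(\Omega_s)$ be equal to
$\sin(\pi(\log y-s))$ on $\Omega_s$ and to zero elsewhere. By Fubini's theorem,
\[
\int_\R\|\chi_s\|^2ds=\frac{\mu(M)}{2},\qquad
\int_\R\int_{\Omega_s}y^2|\nu|^2d\mu\,ds=\int y^2|\nu|^2d\mu,
\]
the norm being that of $L^2(\mu)$. In view of \eqref{nuQ} there is an $s$ with
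$\chi_s\ne0$ and $\int_{\Omega_s}y^2|\nu|^2d\mu\le6n^2Q\|\chi_s\|^2$. For this $s$,
\[
\int_{\Omega_s}|\nu|^2d\mu\le b^2\|\chi_s\|^2,\qquad\text{where}\quad
b:=n\sqrt{6Q}\,e^{-s}.
\]
Since $0\le\chi_s\le1$, the Cauchy--Schwarz inequality gives
$\int|\nu|\chi_s^2\,d\mu\le b\|\chi_s\|^2$. By \eqref{nuconf} we also have
$|\nabla\chi_s|\le\pi|\nu|/n$ on $\Omega_s$. With $\Omega=\Omega_s$ it follows that
\[
E_0(\theta)\le\frac{q_\theta(\chi_s)}{\|\chi_s\|^2}\le\frac{\pi^2b^2}{n^2}+\theta b
\le3\theta b\qquad\text{for }\theta\ge3b/n .
\]
Thus $h=3b$ is admissible, and Theorem \ref{Main} bounds the Dirichlet eigenvalues
$\lambda_k$ of $-\Delta_\rho$ on $\Omega_s$ by
$10^4\cdot54\,e^{-2s}Q\,\lambda_k(\Sph^n)$.

Finally, a function $u\in H^1_0(\Omega_s)$, extended by zero, has energy
\[
\int y^2|\nabla u|^2d\mu\le e^{2s+2}\int|\nabla u|^2d\mu
\]
with respect to $g$. By the min-max principle
$\lambda_k(M,g)\le e^{2s+2}\lambda_k$, and the theorem follows because $54e^2<400$.
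\end{proof}

Hyperbolic space and the sphere with a point removed are conformal to open subsets
of $\R^N$, so Theorem \ref{Conf} applies to their closed submanifolds. The
trace-free second fundamental form is conformally invariant, and hence
$|A^\circ|_g$ is its norm computed in the space form. If $H$ now denotes the mean
curvature vector in the space form, the Gauss equation there is
$\Scal_g+|A^\circ|_g^2=n(n-1)(|H|^2/n^2+\kappa)$. This identifies $Q$, and
\eqref{ReillyOne} extends as follows.

\begin{corollary}\label{SpaceForms}
Let $M$ be a closed manifold of dimension $n\ge3$, immersed with any positive
codimension in a complete simply connected space of constant curvature
$\kappa\in\R$. Then for all $k\ge1$,
\[
\lambda_k(M)\le4\cdot10^6\,\Big\langle\frac{|H|^2}{n^2}+\kappa\Big\rangle\,\lambda_k(\Sph^n).
\]
\end{corollary}

\begin{remark}\rm
For $\kappa\ge0$ the conclusion holds also when $n=2$, by Theorem \ref{Main}. Our
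argument does not cover surfaces in hyperbolic space, since \eqref{nuQ} is not
available for $n=2$. In that case the bound of \cite{Kok} already has the Weyl
exponent, with a constant depending on the codimension.
\end{remark}

\section{Examples}\label{Examples}

For a round sphere of any radius in $\R^{n+1}$, \eqref{MainIneq} becomes an equality
for every $k$ when $10^4$ is replaced by $1$. The supremum of
$\lambda_k(M)/\langle|H|/n\rangle^2$ over all closed immersed $n$-manifolds is
thereby located between $\lambda_k(\Sph^n)$ and $10^4\lambda_k(\Sph^n)$, for all $k$
and $n$. Likewise a geodesic sphere of radius $R$ in hyperbolic space of curvature
$-1$ has $|H|^2/n^2-1=\sinh^{-2}R$ and $\lambda_k=\lambda_k(\Sph^n)\sinh^{-2}R$. So
only the numerical constant in Corollary \ref{SpaceForms} can be improved, even when
the two terms in the average nearly cancel.

We next show that the exponent in $\langle|H|\rangle$ cannot be lowered. Consider
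the smooth convex hypersurfaces
\[
M_m:=\Big\{x\in\R^{n+1}:\sum_{a=1}^{n+1}x_a^{2m}=1\Big\},\qquad m=1,2,\dots,
\]
which lie between the spheres of radii $1$ and $\sqrt{n+1}$ and converge to the
boundary of a cube. Their radial projections onto $\Sph^n$ are bi-Lipschitz
uniformly in $m$, so $\lambda_1(M_m)\ge c(n)>0$. The total mean curvature of convex
bodies is monotone under inclusion, so $\int_{M_m}|H|$ is bounded. Outside any
fixed neighborhood of the $(n-1)$-dimensional faces of the cube, $H$ tends to zero
uniformly, and the part of $M_m$ inside a thin neighborhood has uniformly small
volume. H\"older's inequality therefore gives
\[
\langle|H|^p\rangle\to0\qquad\text{for }0<p<1 .
\]
Consequently not even $\lambda_1$ admits a bound
$C(n)\langle|H|^p\rangle^{2/p}$ with $p<1$. In the same example $\langle|H|\rangle$
is bounded away from zero, by \eqref{MainIneq}, while $|H|$ concentrates on sets of
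vanishing volume. Hence $\langle|H|^2\rangle\to\infty$. The bounds \eqref{ReillyOne}
and \eqref{Question} become empty in the limit, whereas \eqref{MainIneq} remains of
the correct order for every $k$.

Finally, a closed minimal submanifold $M$ of a unit sphere has Euclidean mean
curvature $|H|=n$. Theorem \ref{Main} then gives
\[
\lambda_k(M)\le10^4\,\lambda_k(\Sph^n),
\]
so that, up to an absolute factor, the totally geodesic sphere maximizes every
eigenvalue among such submanifolds, whatever their dimension and codimension.

\end{document}
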